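# Non-rational cubical polytopes, and cubical polytopes with prescribed deformation cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ we construct a cubical $d$-polytope that cannot be realized with rational coordinates. This settles a long-standing problem. For $d\ge5$, every real algebraic number is needed to realize some cubical $d$-polytope. We also show that, for every $d\ge4$, every nonzero pointed polyhedral cone is the deformation cone of a cubical $d$-polytope. A single combinatorial type yields all cones with a bounded number of facets. In particular, Minkowski indecomposable cubical polytopes exist in every dimension $d\ge4$.

## 1. Introduction

A polytope is *cubical* if all its proper faces are combinatorial cubes. We ask how strongly this condition constrains geometry, in two classical senses.

**Coordinates.** A *realization* of $P$ over a field $\mathbb K\subseteq\mathbb R$ is a polytope with the face lattice of $P$ and vertex coordinates in $\mathbb K$. Simple polytopes, simplicial polytopes and, by Steinitz's theorem, all 3-polytopes have rational realizations. Perles found a non-rational 8-polytope (see [Z]). Richter-Gebert [RG] showed that all real algebraic numbers are needed to realize 4-polytopes. These examples are not cubical. Ziegler [Z] records it as "a long-standing open problem whether every cubical polytope has a rational realization", and singles out dimension 4.

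**Theorem A.** *For every $d\ge4$ there is a cubical $d$-polytope that can be realized over $\mathbb K$ only if $\sqrt5\in\mathbb K$.*

**Theorem B.** *For every $d\ge5$ and every real algebraic number $\alpha$, there is a cubical $d$-polytope that can be realized over $\mathbb K$ only if $\alpha\in\mathbb K$.*

**Minkowski summands.** The *deformation cone* $\mathrm{DC}(P)$ consists of the nonnegative edge weights $\lambda$ for which some map $p$ on the vertices satisfies $p(v)-p(u)=\lambda_{uv}(v-u)$ on every edge $uv$. It parametrizes the Minkowski summands of dilates of $P$, up to translation. The polytope is *indecomposable* if this cone is a ray. The best previous results known to us are the following.

- Every combinatorial $d$-cube has a simplicial deformation cone of dimension $d$ [CDGRY].
- Curtis, O'Brien, Padrol and Poullot [COPP] bound $\dim\mathrm{DC}$ for polytopes combinatorially equivalent to zonotopes with quadrilateral 2-faces. They exhibit a cubical 3-polytope with a non-simplicial cone. Building on [S2], they prove $\dim\mathrm{DC}\ge3$ for all cubical 3-polytopes.
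- Smilansky [S1] asked whether every triangle-free polytope, and every cubical polytope, is decomposable. Pineda-Villavicencio [PV] constructed indecomposable polytopes with only quadrilateral 2-faces for all $d\ge4$. Folkerts found an indecomposable cubical 4-polytope, as reported in [PV, §1.1].

We determine all deformation cones of cubical polytopes in each dimension $d\ge4$.

**Theorem C.** *For all $d\ge4$ and $N\ge1$ there is a cubical $d$-polytope $P$ with the following property. Every nonzero pointed polyhedral cone with at most $N$ facets is linearly isomorphic to the deformation cone of some realization of $P$.*

The case of a ray answers Smilansky's question on cubical polytopes negatively for every $d\ge4$. Theorems A and C fail for $d=3$, by the results quoted above. We do not know whether Theorem B holds for $d=4$.

**Sources of ideas.** The pentagon as a source of irrationality goes back to Perles. Triangular prisms are used to transmit projective information by Richter-Gebert [RG] and by Brehm (see [Z]). Lemma 1 is a local relative of deformed products [AZ]. Section 5 uses a convex version of "pillowing" from hexahedral meshing [MT], together with edge dependencies in trapezoids, in the spirit of [PP]. No proof relies on a computer.

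## 2. Bending a support function

Write $h_P$ for the support function of $P$, and $P^u$ for the face that maximizes $u$. For a face $F$, let $N_P(F)$ be its closed normal cone and $\operatorname{dir}F$ the linear space parallel to it. Put $t_+=\max(t,0)$.

A map $H$ on an open subset of $\mathbb R^d$ is *$P$-linear* if, for every vertex $v$, it agrees on $N_P(v)$ with a linear map $H_v$.

**Lemma 1.** *Let $P\subset\mathbb R^d$ be a cubical $d$-polytope, $d\geq 2$, and let $f:\mathbb R^d\to\mathbb R$ be positively homogeneous. Suppose that near every $u\ne0$ we have $f=h_W\circ H$, where $W\subset\mathbb R^r$ is a polytope, $H$ is a $P$-linear map to $\mathbb R^r$, and $(W,H)$ comes from a finite list. Suppose that $F=P^u$ and $G=W^{H(u)}$ satisfy:*

*(a) $G$ is a combinatorial cube, possibly a point;*

*(b) the restriction of $H$ to the relative interior of $N_P(F)$ is transversal at $u$ to $(\operatorname{dir}G)^\perp$.*

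*Then for all small $\varepsilon>0$, the function $h_P+\varepsilon f$ is the support function of a cubical $d$-polytope $P'$. Near $u$, the normal cones of $P'$ are the sets*
$$N_P(F')\cap H^{-1}N_W(G'),$$
*where $F'$ and $G'$ are nonempty faces of $F$ and $G$. The face $(P')^u$ is combinatorially $F\times G$, and its vertex $(v,w)$ is the point $v+\varepsilon H_v^{\mathsf T}w$.*

*Proof.* Let $A=\operatorname{dir}F$ and $B=\operatorname{dir}G$, and let $\pi$ be the orthogonal projection onto $B$. The maps $H_v$ with $v\in F$ have a common restriction $H_0$ to $A^\perp$. By (b), $\pi H_0$ maps onto $B$. Choose a linear map $\chi$ such that $(\pi H_0,\chi):A^\perp\to B\times\mathbb R^k$ is bijective.

For small $a\in A$ and $b\in A^\perp$ we have $H(u+a+b)=H(u+a)+H_0b$. Hence
$$u+a+b\longmapsto\bigl(a,\ \pi H(u+a+b),\ \chi b\bigr)$$
is a piecewise linear homeomorphism near $u$. It carries each set in the statement to the product of a normal cone of $F$ in $A$, a normal cone of $G$ in $B$, and $\mathbb R^k$. So near $u$ these sets form a polyhedral subdivision dual to $F\times G$.

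On the cell $(v,w)$, the function $h_P+\varepsilon f$ is linear with gradient $v+\varepsilon H_v^{\mathsf T}w$. Across a wall of type (vertex, edge), $h_P$ is linear, and $f$ has a strictly convex bend by (b). Across a wall of type (edge, vertex), $h_P$ has a strictly convex bend, and so does $h_P+\varepsilon f$ for small $\varepsilon$. Only finitely many such conditions on $\varepsilon$ occur.

Thus $h_P+\varepsilon f$ is locally convex away from $0$, hence convex, and its domains of linearity are as stated. Every proper face of $P'$ is combinatorially a product of two cubes. ∎

We obtain (b) from the parametric transversality theorem [GP, §2.3]. If $H$ depends smoothly on a parameter, and its derivative with respect to that parameter is always surjective, then (b) holds everywhere for almost every parameter value.

**Corollary 2.** *Let $P$ be cubical, and let $\ell_1,\dots,\ell_k:\mathbb R^d\to\mathbb R$ be $P$-linear. After adding arbitrarily small linear functions to the $\ell_i$, the normal fan of $P$ cut along the sets $\{\ell_i=0\}$ is the normal fan of a cubical polytope.*

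*Proof.* Perturb $\ell_1$ so that it vanishes on no ray of the fan. Apply Lemma 1 with $W=[0,1]$ and $H=\ell_1$, and repeat. ∎

We will often use two elementary facts. No three vertices of a polytope are collinear, and no three edges at a vertex are coplanar.

## 3. Proof of Theorem A

We build a closed path of eight edges that carries a pentagon of edge directions. In every realization, the pentagon is planar and keeps its projective shape along the path. It returns with its labels shifted by one.

### 3.1. The trapezohedron

Identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$, and write $[\theta,s]=(e^{i\theta},s)$. Let $\nu=(0,1)$, and let $\rho$ be the rotation by $72^\circ$ about $\nu$. For small $\kappa>0$ and $j\in\mathbb Z/5$, put
$$U_j=[72^\circ j+36^\circ,\ 1/\kappa],\qquad L_j=[72^\circ j,\ -\kappa].$$
These points are the vertices of a pentagonal antiprism. Its polar $T$ has vertices $o,c,a_j,b_j$ and ten quadrilateral facets:

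- the *upper* facets $o\,a_j\,b_j\,a_{j+1}$, with normals $U_j$;
- the *lower* facets $c\,b_{j-1}\,a_j\,b_j$, with normals $L_j$.

Translate $T$ along the axis so that $o=0$. Then $h_T$ is $\rho$-invariant. It vanishes on $\operatorname{cone}(U_0,\dots,U_4)$, which has $\nu$ in its interior.

A *window* is the complex formed by the five upper facets and three consecutive lower facets.

**Lemma 3.** *If some 2-faces of a polytope form a copy of a window, then its vertices $o,a_0,\dots,a_4$ lie in an affine 3-space.*

*Proof.* Say the lower facets have normals $L_1,L_2,L_3$, and let $E=\operatorname{aff}(o,a_0,a_1,a_2)$. If $E$ contains three vertices of a quadrilateral face, it contains the fourth. Apply this to the faces labelled $U_0,U_1,L_1,L_2,U_2,L_3,U_3$, in this order. We find that $E$ contains $b_0,b_1,c,b_2,a_3,b_3,a_4$. ∎

### 3.2. Six vectors

Let
$$q_1=[-80^\circ,-1],\qquad q_2=[80^\circ,-1],\qquad q_3=[180^\circ,20],$$
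and let $q_{i+3}=\rho q_i$. Thus $q_4,q_5,q_6$ have angles $-8^\circ,152^\circ,252^\circ$.

**Lemma 4.** *For small $\kappa$ the following hold.*

*(i) For $k=1,2,3$, some linear functional is positive on $q_k,\dots,q_{k+3}$ and on $\nu$.*

*(ii) For $k=1,\dots,4$, the interior of $\operatorname{cone}(q_k,q_{k+1},q_{k+2})$ contains all the $U_j$.*

*(iii) The interior of $\operatorname{cone}(q_1,q_2,q_3)$ contains the eight normals of a window. So does the interior of $\operatorname{cone}(q_k,\dots,q_{k+3})$ for $k=1,2,3$.*

*Proof.* (i) Consider $(z,s)\mapsto\operatorname{Re}(e^{-i\theta}z)+s/10$. Since $\cos80^\circ>1/10$, this functional is positive on $q_1,\dots,q_4,\nu$ for $\theta=0$, and on $q_2,\dots,q_6,\nu$ for $\theta=72^\circ$.

(ii) In each triple, all three angular gaps are less than $180^\circ$. So a strictly positive combination of the triple is a multiple of $\nu$, and this multiple is positive by (i). Thus $\nu$ is an interior point of the cone. The directions of the $U_j$ tend to $\nu$ as $\kappa\to0$.

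(iii) The interior of $\operatorname{cone}(q_1,q_2,\nu)$ contains $[\theta,0]$ for $|\theta|<80^\circ$. It therefore contains $L_{-1},L_0,L_1$ for small $\kappa$. Each cone in (iii) contains this cone or its image under $\rho$, and also contains a cone from (ii). ∎

Fix such a $\kappa$.

### 3.3. A twisted ring of orthants

For $u\in\mathbb R^d$ define
$$t_1=u_1-u_2,\qquad t_2=u_2-u_3,\qquad t_3=|u_1|+|u_4|-t_1-t_2,$$
$$m_1=(u_1)_+-(u_2)_+,\qquad m_2=(u_2)_+-(u_3)_+,\qquad m_3=(u_3)_+ .$$
Let $X=\{t_1,t_2,t_3>0\}$. On $X$ we have $0\le m_i\le t_i$. The maps
$$H^-=\sum_{i=1}^3t_iq_i,\qquad H^+=\sum_{i=1}^3\bigl((t_i-m_i)q_i+m_i\,\rho q_i\bigr)$$
are linear on every orthant. We use $H^\pm$ where $\pm u_4\ge0$. At a point of $X$ with $u_4=0$,
$$\text{either }\ u_1<0\ \text{ and }\ H^+=H^-,\qquad\text{or }\ u_3>0\ \text{ and }\ H^+=\rho H^-. \tag{1}$$

For $k=0,\dots,3$, let $C_k^\pm$ be the part of $X$ where
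$$u_1,\dots,u_k>0,\qquad u_{k+1},\dots,u_3<0,\qquad \pm u_4>0,\qquad u_5,\dots,u_d>0 .$$
Fix positive values of $t_1,t_2,t_3,u_5,\dots,u_d$. Then $(u_1,u_4)$ ranges over the closed curve $|u_1|+|u_4|=t_1+t_2+t_3$. This curve runs cyclically through the eight cells
$$C_3^-,\ C_2^-,\ C_1^-,\ C_0^-,\ C_0^+,\ C_1^+,\ C_2^+,\ C_3^+, \tag{2}$$
crossing one coordinate hyperplane at each step.

As the curve traverses $C_k^+$ for $k\ge1$, the coefficient $m_k$ grows from $0$ to $t_k$. Meanwhile $m_i=t_i$ for $i<k$, and $m_i=0$ for $i>k$. Hence $H^\pm$ maps each of the eight cells onto the interior of a cone in Lemma 4(iii). It maps each of the eight walls between them onto the interior of a cone in Lemma 4(ii).

In each cell choose preimages of the normals of a window. In each wall choose preimages of the $U_j$.

### 3.4. The polytope

Let $\ell_i=\delta\|u\|_1-t_i$ for $i=1,2,3$. Take $\delta>0$ so small that all $\ell_i$ are negative at the chosen points. Apply Corollary 2 to the cube $[-1,1]^d$. After a small perturbation of the $\ell_i$, we obtain a cubical polytope $P$ with these properties:

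- The function $g=\sum_i(\ell_i)_+$ is $P$-linear, and is positive at every nonzero point outside $X$.
- The parts of the eight cells and walls where all $\ell_i<0$ are the relatively open normal cones of the vertices and edges of a cycle $v_1,\dots,v_8$ of $P$, numbered as in (2). They contain the chosen points, and $g$ vanishes on them.

By compactness, choose $M>0$ so that both maps $H^\pm+Mg\nu$ send every nonzero point outside $X$ into the interior of $\operatorname{cone}(U_0,\dots,U_4)$. Define
$$f=\begin{cases}h_T(H^\pm+Mg\nu)&\text{on }X\cap\{\pm u_4\ge0\},\\0&\text{outside }X.\end{cases}$$
This is well defined by (1), because $h_T$ and $\nu$ are $\rho$-invariant. We check the hypotheses of Lemma 1.

*Local form.* Near a nonzero point outside $X$ we have $f=0$. Near a point of $X$ we have $f=h_T\circ H$ with $H$ a $P$-linear map. In the second case of (1), one uses $\rho H^-$ in place of $H^-$.

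*Condition (a).* On $X$, the vector $H^\pm$ is a nontrivial nonnegative combination of four consecutive $q_i$. So $H^\pm+Mg\nu\ne0$ by Lemma 4(i). This vector therefore exposes a proper face of $T$, which is a cube.

*Condition (b).* Treat $q_1,q_2,q_3$ as parameters, keeping $q_{i+3}=\rho q_i$. The derivative of $H^\pm$ with respect to $q_1$ is $t_1I$ or $(t_1-m_1)I+m_1\rho$. Both are invertible on $X$. So an arbitrarily small perturbation of the $q_i$ achieves (b). It preserves (1), and the other properties we use are open conditions. In particular, the images of the normal cones along the cycle still contain the required $U_j$ and $L_j$.

Let $P'$ be the resulting cubical $d$-polytope. Write $w^k$ for its vertex $(v_k,w)$, labelled using $H^-$ for $k\le4$ and $H^+$ for $k\ge5$. In accordance with (1), put
$$o^9=o^1,\qquad a_j^9=a^1_{j-1},\qquad b^9_j=b^1_{j-1}.$$
By Lemma 1, for $k=1,\dots,8$:

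**(P1)** The vertices $w^k$, for $w$ in some window, form a copy of that window made of 2-faces of $P'$.

**(P2)** For each $j$, the quadrilaterals $o^ka_j^kb_j^ka_{j+1}^k$ and $o^{k+1}a_j^{k+1}b_j^{k+1}a_{j+1}^{k+1}$ are opposite facets of a 3-face of $P'$, with corresponding vertices adjacent.

### 3.5. Every realization needs $\sqrt5$

Take any realization of $P'$ over $\mathbb K$, and keep the names of the vertices. Let $l_j^k$ be the line spanned by $a_j^k-o^k$. By (P1) and Lemma 3, the five lines $l^k_0,\dots,l^k_4$ lie in a 3-dimensional linear space $E_k$. Any three of them span $E_k$.

Let $e=o^{k+1}-o^k$. We claim that $e\notin E_k$. Otherwise the 3-face in (P2) with $j=0$ would have affine hull $o^k+E_k$. It would then contain the edge $o^ka_2^k$, a fourth edge at a vertex of a 3-cube. Likewise $e\notin E_{k+1}$.

By (P2), $o^ko^{k+1}a_j^{k+1}a_j^k$ is a 2-face. So $l_j^k$ and $l_j^{k+1}$ agree modulo $e$. Projection along $e$ is therefore an isomorphism $E_k\to E_{k+1}$, defined over $\mathbb K$, that sends $l_j^k$ to $l_j^{k+1}$.

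Composing the eight projections gives $\gamma\in\mathrm{GL}(E_1)$, defined over $\mathbb K$, with $\gamma l^1_j=l^1_{j-1}$. Its fifth power fixes five lines in general position, so $\gamma^5=sI$ for some $s\in\mathbb K^\times$. Since $(\det\gamma)^5=s^3$, the map
$$\gamma'=s^{-2}(\det\gamma)^3\,\gamma$$
has order exactly 5. A real $3\times3$ matrix of order 5 has eigenvalues $1,\omega,\bar\omega$, where $\omega$ is a primitive fifth root of unity. Hence $\mathbb K$ contains $\operatorname{tr}\gamma'=(1\pm\sqrt5)/2$. ∎

## 4. Proof of Theorem B

Let $\mathcal Q$ be a nonempty set of quadrilateral 2-faces of a polytope $V$. A *flat copy* of $\mathcal Q$ in a polytope $V'$ is an injective map from the vertices of these quadrilaterals to vertices of $V'$ that sends their edges to edges and keeps each quadrilateral planar. The quadrilaterals need not become faces.

**Proposition 5.** *Let $V$ have dimension $d-1\ge3$. There is a cubical $d$-polytope with a vertex whose vertex figure, in every realization, contains a flat copy of $\mathcal Q$.*

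**Proposition 6.** *For every real algebraic $\alpha$ there are a 4-polytope $V$ and a set $\mathcal Q$ with the following property. If a polytope of any dimension with coordinates in $\mathbb K$ contains a flat copy of $\mathcal Q$, then $\alpha\in\mathbb K$.*

A polytope over $\mathbb K$ has vertex figures over $\mathbb K$. So Theorem B follows by applying Proposition 5 to the polytope of Proposition 6, or to an iterated pyramid over it.

### 4.1. Proof of Proposition 5

For each vertex $v$ of $V$, put $g_v=(v,1)\in\mathbb R^d$.

**One quadrilateral.** Let $A\in\mathcal Q$ have vectors $g_1,\dots,g_4$, in cyclic order, spanning $E_A$. In suitable coordinates on $E_A$ they are positive multiples of
$$(1,0,1),\quad(0,1,1),\quad(-1,0,1),\quad(0,-1,1).$$
Put $b_i=g_i+g_{i+1}$ and $c=b_1+(0,0,1)$, and let $T_A$ be the convex hull of $0$, $c$, the $g_i$ and the $b_i$.

Six facets of $T_A$ are relevant. The functionals $(\pm1,\pm1,-1)$ expose the parallelograms $0\,g_i\,b_i\,g_{i+1}$. The functionals $(1,0,0)$ and $(0,1,0)$ expose the quadrilaterals $g_1b_1cb_4$ and $g_2b_1cb_2$.

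In any copy of these six faces in a polytope, the affine hull of $0,g_1,g_2,g_3$ successively contains $b_1,b_2,c,b_4,g_4$. So it suffices to find a cubical polytope containing copies of these six faces for all $A$, with the vertices $0$ and $g_v$ shared among the copies.

The six functionals generate the pointed cone
$$\Gamma_A=\{\xi:\ \xi_3\le0,\ \xi_3\le\xi_1,\ \xi_3\le\xi_2\}.$$
It is the union of the normal cones of $T_A$ at $0,g_1,g_2,b_1$. Every nonzero element of $\Gamma_A$ exposes a face of one of the six quadrilaterals. The same holds on some open convex cone $\Gamma'_A\supset\Gamma_A\setminus\{0\}$ with $0\notin\Gamma'_A$.

**All quadrilaterals together.** Define
$$\psi_A=h_{T_A}-\sum_{v\in A}\langle g_v,\cdot\rangle_+,\qquad\varphi=\sum_v\langle g_v,\cdot\rangle_++\sum_{A\in\mathcal Q}\psi_A .$$
Let $V^*=\{u:\langle g_v,u\rangle\le0\text{ for all }v\}$. A point of $V^*\setminus E_A^\perp$ exposes the same face in $T_A$ as in $\sum_{v\in A}[0,g_v]$. So $\psi_A$ vanishes near every such point.

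Choose $\nu$ in the interior of $V^*$. For each $A$, choose $z_A\in V^*$ orthogonal to exactly those $g_v$ with $v\in A$. Let $D$ be the convex hull of $\nu$ and the $z_A$.

Near $z_A$ we have $\varphi=h_{T_A}$. Any other point of $D$ is orthogonal to at most two of the $g_v$. Near such a point, $\varphi$ is the support function of a point, a segment or a parallelogram.

Call $z$ *good* if $\varphi=h_W$ near $z$, where $W$ is one of these finitely many polytopes and $W^z$ is a cube. The good points form an open cone.

Replace each $z_A$ by the six points $z_A+\eta n$, where $n$ runs over vectors representing the six functionals on $E_A$. Let $D'$ be the convex hull of these points and $\nu$. For small $\eta>0$, all these points restrict on each $E_A$ to elements of $\Gamma'_A$, and hence so does all of $D'$. Since $D'$ is also close to $D$, it consists of nonzero good points.

**Closing up.** Choose a pointed cone
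$$\Omega=\{u:\langle\ell_i,u\rangle\le0\text{ for all }i\}$$
that has $D'$ in its interior and whose nonzero points are good. By perturbation, assume that any $d$ of the finitely many $\ell_i$ are independent. Then $P=\sum_i[0,\ell_i]$ is a cubical zonotope, and $\Omega$ is its normal cone at $0$.

Take $M$ with $M\langle\ell_i,\nu\rangle<-1$ for all $i$. The $P$-linear map $u\mapsto u+Mh_P(u)\nu$ is the identity on $\Omega$. Since $\langle\ell_i,u\rangle\le h_P(u)$, it sends all other points into the interior of $\Omega$.

Let $H$ be this map followed by a generic $\theta\in\mathrm{GL}_d(\mathbb R)$ close to the identity. Then $H$ sends nonzero points to good points, and parametric transversality gives (b). Apply Lemma 1 to $f=\varphi\circ H$. The interior of $\theta\Omega$ contains all the points $z_A+\eta n$. So the resulting cubical polytope has among its faces the images under $\varepsilon\theta^{\mathsf T}$ of the six quadrilaterals of every $T_A$. ∎

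### 4.2. Proof of Proposition 6

We use a classical consequence of the von Staudt constructions (see [M], [Z]). *There is a finite non-collinear set $S\subset\mathbb P^2(\mathbb R)$ such that, if a configuration in $\mathbb P^2(\mathbb K)$ has exactly the same collinear triples, then $\alpha\in\mathbb K$.* To obtain it, mark $0,1,\infty$ and all real roots of the minimal polynomial of $\alpha$ on a line, and encode by incidences that each of the latter is a root.

Enlarge $S$ to a finite set $S'$ that contains all intersection points of lines spanned by $S$, and in which every point belongs to a collinear triple. Represent its points by vectors $p\in\mathbb R^3\subset\mathbb R^4$, and let $\Sigma_p=\mathbb S^3\cap p^\perp$.

**Nodes.** For each collinear triple $p,q,r$ in $S'$, choose two points $b$ on the circle $\Sigma_p\cap\Sigma_q\cap\Sigma_r$. To each attach a triangle $K_b\subset\operatorname{span}(p,q,r)$ with sides parallel to $p,q,r$.

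For one non-collinear triple $p,q,r$ in $S$, take $b=e_4$ and attach $K_b=\operatorname{conv}(0,p,q,r)$. Call all these points $b$ *nodes*, and choose them distinct. Each $K_b$ has three marked edges, parallel to its $p,q,r$.

For the marked edge parallel to $p$, choose a unit vector $n\in\operatorname{span}K_b$ that exposes it. Take the closed spherical cap with centre $b\cos r_0+n\sin r_0\in\Sigma_p$ and a fixed small radius $r_0$. Assign this cap to the *family* of $p$. It has $b$ on its boundary. Its boundary point opposite to $b$ lies in $\Sigma_p$ and in no other cap.

**Chains of caps.** For each $p$, join the opposite points of its caps by a piecewise geodesic tree in $\Sigma_p$, with these points as its leaves. The tree should leave these caps radially and otherwise avoid all caps. We can make the trees pairwise disjoint. Indeed, each can be chosen to meet the other spheres in finitely many points, and a 2-sphere stays connected after removing finitely many points and disjoint small discs.

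Cover each tree by new caps centred on it. Use small caps at the corners and branch points, and strings of much smaller caps along the remaining arcs. Arrange that:

- within a family, only neighbours along the tree meet;
- the boundaries of two neighbours cross in two points of $\Sigma_p$, called *sites* of $p$, which lie in no third cap;
- no new cap meets a cap of another family.

Let $B$ be the convex hull of all sites and nodes. The centre of each cap in family $p$ exposes a polygonal face of $B$ lying in $p^\perp$. Neighbouring polygons share an edge.

Perturb the sites of $p$ generically within $p^\perp$. The polygons break into triangular faces, connected through common edges. Each is exposed by a vector of $p^\perp$ close to the centre of its cap.

**The polytope.** Put $K_b=[0,p]$ for each site $b$ of $p$. For small $\varepsilon>0$, let
$$V=\operatorname{conv}\bigcup_b\,(b+\varepsilon K_b).$$
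Every triangle of family $p$ gives a face of $V$ that is a triangular prism with three edges parallel to $p$. We call these its *$p$-edges*. If the triangle contains a node, we adjust the exposing vector slightly within $p^\perp$, and the marked edge is one of the three. Let $\mathcal Q$ be the set of quadrilateral faces of all these prisms.

**Flat copies.** Consider a flat copy of $\mathcal Q$ over $\mathbb K$. The lines of the three $p$-edges of a prism are pairwise coplanar. They are not all coplanar, since three edges at a vertex never are. So they meet in a point of projective space.

Prisms that share a quadrilateral give the same point. We thus obtain a $\mathbb K$-point $\hat p$ on the lines of all $p$-edges. It is not an endpoint of any of them, since no three vertices are collinear.

If $p,q,r\in S'$ form a collinear triple, then $\hat p,\hat q,\hat r$ lie on the three side lines of a triangle, away from its vertices. So they are distinct. They lie in the planes of both triangles attached to the triple. These planes differ, because a polygonal section of a polytope cannot contain two disjoint 3-cycles of edges. Hence $\hat p,\hat q,\hat r$ are collinear.

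For the triple at $e_4$, the three points lie on three non-coplanar lines through a vertex, and differ from that vertex. So they are not collinear.

Finally, suppose that $p,q,r\in S$ are not collinear, but $\hat p,\hat q,\hat r$ lie on a line $L$. For $s\in S\setminus\{p\}$, let $t\in S'$ be the intersection of the lines $ps$ and $qr$. The statement on collinear triples gives $\hat t\in L$, and then $\hat s\in L$. So all of $S$ maps into $L$, which contradicts the previous paragraph.

Thus the points $\hat s$, $s\in S$, have exactly the collinear triples of $S$. A generic projection to $\mathbb P^2(\mathbb K)$ shows that $\alpha\in\mathbb K$. ∎

## 5. Proof of Theorem C

We attach a thin layer of $d$-cubes to a zonotope along a network of facets. Each cycle of the network imposes at most one linear relation on the deformations, and we can prescribe that relation.

Put $n=d-1\ge3$ and $M=N+10$. Fix an integer $J\ge3$ with $J^2\ge2nJM+N$.

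### Step 1. A graph in a grid

Let $\Pi$ be the $2n$-cycle that starts at $0$ and takes the steps $e_1,\dots,e_n,-e_1,\dots,-e_n$. Its translates $2a+\Pi$, for $a\in\{0,\dots,J-1\}^n$, are disjoint. Add grid edges to obtain a connected graph $\Gamma$ on $\{0,\dots,2J-1\}^n$ with no other cycles.

Let $R\subset\mathbb Z^n$ consist of the lattice points on the dilate $M\Gamma$, together with all lattice neighbours of the vertices of $M\Gamma$. As an induced subgraph of $\mathbb Z^n$, the set $R$ is a subdivision of $\Gamma$ with some leaves attached. Its cycles, called *loops*, are disjoint, and each uses all $n$ directions. The set $R$ contains no unit square, and it meets every unit cube in a connected subgraph.

Write $\|t\|=\operatorname{dist}(t,M\mathbb Z)$. For $z\in R$, define on $z+[-1,1]^n$ the function
$$h_z(x)=3-2\sum_ir_i(x_i).$$
Here $r_i(t)=\min(1,\|t\|)$, except that $r_i(t)=\|t\|$ if $z$ is a leaf attached in direction $i$.

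Among the lattice points of its domain, $h_z$ is positive on those in $R$ and negative on the others. Functions at neighbouring points of $R$ agree on their common domain. Finally, we can write
$$h_z(x)=\langle y_z,(x,1)\rangle-\sum_i\alpha_{z,i}|x_i-z_i|,\qquad\text{with }\alpha_{z,i}=0\text{ if }\|z_i\|\ge2. \tag{3}$$

### Step 2. The zonotope and the valves

Let $I=\{-2,\dots,M(2J-1)+2\}$. Take $d$ families $\mathcal G_1,\dots,\mathcal G_d$ of $|I|$ generators each. For $j\ne i$ we will choose a bijection $\pi_j:\mathcal G_i\to I$. For $g\in\mathcal G_i$, set
$$g=e_i-\delta\sum_{j\ne i}\pi_j(g)e_j+O(\delta^2).$$
Here $\delta>0$ is small, and the error terms are chosen so that any $d$ generators are independent. Then $Z=\sum_g[-g,g]$ is a cubical zonotope.

Fix $j$. Divide the $j$-th coordinate by $\delta$ and write it last. In the chart $u=(x,1)$, the hyperplanes $g^\perp$ with $g\notin\mathcal G_j$ converge, as $\delta\to0$, to the hyperplanes $x_i=\pi_j(g)$. Those with $g\in\mathcal G_j$ go to infinity. Call this arrangement *grid $j$*, and call $\pi_j(g)$ the *position* of $g$ in it. In the original coordinates, grid $j$ lies near $e_j$, so different grids share no bounded cells.

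Within one grid, write $g_{i,k}\approx(e_i,-k)$ for the generators. Each $z\in I^n$ corresponds to a facet $F_z$ of $Z$, with centre $c_z$ and outer normal close to $(z,1)$. For $z\in R$, the vertices of $F_z$ are
$$v=c_z+\sum_i\sigma_i\,g_{i,z_i},\qquad\sigma\in\{\pm1\}^n .$$
The facets containing $v$ correspond to the corners of the unit cube at $z$ in the orthant $\sigma$. Let $\mathcal R$ be the set of facets $F_z$, $z\in R$, from all $d$ grids.

Call a position $k$ *usable* if $k\bmod 2M$ lies in $[2,M-2]$. There are $J(M-3)$ usable positions. For each of them, the hyperplane $x_i=k$ is crossed by $J^{n-1}$ loops.

Call $N$ generators $s_1,\dots,s_N\in\mathcal G_1$ *special*, and all others *ordinary*. Choose the bijections so that:

- $s_l$ has position $l+1$ in every grid where it occurs;
- one ordinary generator of each family has position $N+2$ in every grid where it occurs;
- every ordinary generator has a usable position in some grid.

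This is possible because each family occurs in $d-1\ge3$ grids, and $3(J(M-3)-N-1)\ge2JM\ge|I|$.

We now designate some points of loops as *valves*.

- In each grid, each ordinary generator with a usable position gets a *tie loop*. This loop has one valve, at a point where it crosses the hyperplane of that generator.
- In grid 2 we also take $N$ *relation loops*. Each has $N$ consecutive valves, where it crosses the hyperplanes of $s_1,\dots,s_N$.

All these loops can be chosen distinct, because $n|I|+N\le J^2\le J^{n-1}$.

A valve $z$ has $\|z_i\|\ge2$ for exactly one $i$, called its *direction*. It carries a small real parameter $\beta_z$. For all other $z\in R$, put $\beta_z=0$.

### Step 3. A vector field

**Lemma 7.** *If $\delta$ and all $|\beta_z|$ are below a fixed threshold, then the vertices $v$ of the facets in $\mathcal R$ carry vectors $w_v$ with the following properties.*

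*(i) For every facet $F\ni v$ with outer normal $n_F$, the number $\langle n_F,w_v\rangle$ is positive if $F\in\mathcal R$, and negative otherwise.*

*(ii) For every $F_z\in\mathcal R$ there are $y_z$ and $\alpha_{z,k}$, with $\alpha_{z,k}=0$ if $\|z_k\|\ge2$, such that on $F_z$*
$$w_v=(1+\beta_z\sigma_i)\Bigl(y_z-\sum_k\alpha_{z,k}\,\sigma_k\,g_{k,z_k}\Bigr).$$
*Here $i$ is the direction of $z$ if $z$ is a valve.*

*Proof.* Work in one grid. Since $R$ meets unit cubes in connected subgraphs, the formulas in (ii) are consistent provided that, for every edge $z,\ z'=z+e_i$ of $R$,
$$(1+\beta_z)\,\alpha_{z,k}-(1-\beta_{z'})\,\alpha_{z',k}=0\qquad(k\ne i), \tag{4}$$
$$(1+\beta_z)(y_z-\alpha_{z,i}\,g_{i,z_i})-(1-\beta_{z'})(y_{z'}+\alpha_{z',i}\,g_{i,z'_i})=0. \tag{5}$$
For the exact grid and $\beta=0$, formula (3) gives a solution that satisfies (i). We show that, in this case, the left sides of (4) and (5) define a surjective linear map. Its kernel then varies continuously with the data, and the lemma follows.

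For each $k$, the edges of $R$ in directions other than $k$ form a forest. So (4) can be solved for arbitrary right sides.

Next solve (5) for the $y_z$ along a spanning tree. One vector equation remains for each loop. Consider the unknowns $\alpha_{z,i}$ with $z$ on that loop and $\|z_i\|=1$. They do not occur in (4). They enter only the remaining equation of this loop, with coefficients $\pm2g_{i,z_i}$. The loop supplies two different positions in every direction, so these vectors span $\mathbb R^d$. Hence the remaining equations can be solved as well. ∎

Fix $\delta$, and hence $Z$ and $\mathcal R$, once and for all.

### Step 4. The polytope

For small $\varepsilon>0$, let $v'=v+\varepsilon w_v$. Let $P$ be the convex hull of $Z$ and all the points $v'$.

For $F=F_z\in\mathcal R$, write points as $c_z+\sum_kt_kg_{k,z_k}+sy_z$. The points $v,v'$ with $v\in F$ are the vertices of the combinatorial $d$-cube
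$$K_F=\{\,|t_k|\le1-\alpha_{z,k}s\ \text{ for all }k,\quad 0\le s\le\varepsilon(1+\beta_zt_i)\,\}.$$
Here we use that $\alpha_{z,i}=0$ at a valve of direction $i$.

We claim that the facets of $P$ are:

1. the facets of $Z$ outside $\mathcal R$;
2. the facets of the cubes $K_F$ opposite to $F$;
3. the side facets of $K_F$ over the ridges $G=F\cap\tilde F$ with $F\in\mathcal R$ and $\tilde F\notin\mathcal R$.

Those of type 1 are facets by Lemma 7(i). For type 2, the hyperplane has the vertices of $F$ strictly beneath it, and it tends to the hyperplane of $F$ as $\varepsilon\to0$. For type 3, the hyperplane does not depend on $\varepsilon$. By Lemma 7(i), its normal is a strictly positive combination of $n_F$ and $n_{\tilde F}$, so it supports $Z$ exactly in $G$. In every case, all other points lie strictly beneath the hyperplane for small $\varepsilon$.

Every ridge of a listed facet lies in a second listed facet. This is clear except for a ridge of a side facet that lies over a codimension-3 face $E$ of $Z$. In that case, the cycle of facets around $E$ has members both inside and outside $\mathcal R$. So $E$ lies in a second ridge as in item 3. Since the facet graph of $P$ is connected, the list is complete.

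Thus $P$ is cubical, and **its combinatorial type does not depend on the $\beta_z$**.

The facets around an edge of $F_z$ correspond to the corners of an $(n-1)$-cube of the grid. Since $n-1\ge2$ and $R$ contains no unit square, one of these facets is outside $\mathcal R$. So every edge of $Z$ survives in $P$. The graph of $P$ consists of the edges of $Z$, the edges $vv'$, and the edges $u'v'$ for all edges $uv$ of facets in $\mathcal R$.

### Step 5. The deformation cone

A deformation of $P$ restricts to one of $Z$. The 2-faces of $Z$ are parallelograms, so all edges parallel to a generator $g$ have the same weight $\mu_g$. Conversely, any such weights define a map $p$ on the vertices of $Z$.

Let $\tau_v$ be the weight of $vv'$, so that $p(v')=p(v)+\varepsilon\tau_vw_v$. It remains to impose the conditions on the edges $u'v'$. Let $v-u=2g$. The vector $w_u$ is not parallel to $g$, and there are two cases.

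- *The edge is not in the direction of a valve.* Then $w_v-w_u=-2ag$ for a scalar $a$, which is $0$ if $g$ is special. The condition is
$$\tau_u=\tau_v,\qquad\lambda_{u'v'}=\frac{\mu_g-\varepsilon a\tau_u}{1-\varepsilon a}. \tag{6}$$
- *The edge lies in a valve $F_z$ and has its direction.* Then $w_v=qw_u$, where $q=(1+\beta_z)/(1-\beta_z)$. The condition is
$$q\tau_v-\tau_u=(q-1)\mu_g,\qquad\lambda_{u'v'}=\mu_g. \tag{7}$$

Equations (6) and (7), together with the nonnegativity of all weights, describe $\mathrm{DC}(P)$ exactly.

Removing the valves leaves $R$ connected. So by (6), $\tau_v$ has a single value on all non-valve facets of a grid. Choose $q\ne1$ at the valve of every tie loop. Then (7) says that $\mu_g$ equals this value. The generators in position $N+2$ link the grids. Hence all grids have the same value $\tau$, and $\mu_g=\tau$ for every ordinary $g$. Write $\mu_l$ for the weight of $s_l$.

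Now let $C$ be a nonzero pointed cone with at most $N$ facets. Use its facet functionals as coordinates, repeating some if necessary, and normalize them at a relative interior point. This identifies $C$ with $\Lambda\cap\mathbb R^N_{\ge0}$ for a linear space $\Lambda\ni(1,\dots,1)$. The space
$$\Lambda'=\Bigl\{(\mu,\tau):\ \mu\in\Lambda,\ N\tau=\sum_l\mu_l\Bigr\}\subset\mathbb R^{N+1}$$
contains the all-ones vector. So it is defined by $N$ equations of the form $\sum_lc_l(\mu_l-\tau)=0$, some possibly trivial.

Assign one equation to each relation loop. For small $\eta>0$, put $\phi_k=1+\eta(c_1+\dots+c_k)$, and give the $k$-th valve of the loop the ratio $q=\phi_k/\phi_{k-1}$. By (6), $\tau_v$ has a constant value $\tau^{(k)}$ on the ridge just after the $k$-th valve. By (7),
$$\phi_k\,\tau^{(k)}=\tau+\eta\sum_{l\le k}c_l\mu_l. \tag{8}$$
The only remaining requirement is $\tau^{(N)}=\tau$, which is precisely the assigned equation. Therefore $\lambda\mapsto(\mu_1,\dots,\mu_N)$ is an isomorphism from the solution space of all the equations onto $\Lambda$.

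Nonnegative weights give $\mu\in C$. Conversely, let $\mu\in C$. Then $\tau\ge0$ and $0\le\mu_l\le N\tau$. For small $\eta$, independent of $\mu$, equation (8) gives $0\le\tau_v\le2\tau$ for all $v$. For small $\varepsilon$, the weights in (6) are then nonnegative too, since either $a=0$ or $\mu_g=\tau$. Hence $\mathrm{DC}(P)\cong C$. ∎
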